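\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\sM}{\mathsf M}
\newcommand{\wK}{\widetilde K}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{The}{Theorem}[section]
\newtheorem{Prop}[The]{Proposition}
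\newtheorem{Lem}[The]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\begin{document}
\title{Sharp uniform admissibility for reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a connected reductive group over a finite extension of $\mathbb Q_p$ with residue cardinality $q$, and let $d$ be the dimension of its flag variety. We prove that the largest dimension of the space of vectors fixed by the $n$-th principal congruence subgroup in an irreducible smooth representation is $q^{nd}$, up to constant factors. This determines the order of growth in Bernstein's uniform admissibility theorem. When $\G$ is semisimple, we also prove that the discrete series characters are uniformly bounded on compact sets of regular elements, which establishes a conjecture of Kim, Shin and Templier for these groups. There is no restriction on $p$. The proofs bound ranks by Plancherel traces through an integrality argument, as Houdayer and Morando did for groups acting on trees, but separately for each value of a coarse infinitesimal character.
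\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The representation theory of reductive $p$-adic groups rests on admissibility: in an irreducible smooth representation, each compact open subgroup fixes a finite-dimensional space of vectors. In 1974, Bernstein showed that this dimension is bounded independently of the representation \cite{Be74}, and deduced that these groups are of type~I. The present paper is about the size of the bound.

Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\fo$, uniformizer $\varpi$ and residue cardinality $q$. Let $\G\subset\GL_m$ be a connected reductive $F$-group, and put
$$
G=\G(F),\qquad K_n=G\cap\bigl(1+\varpi^n\mathrm M_m(\fo)\bigr),\qquad d=\tfrac12(\dim\G-\rank\G),
$$
where the rank is the absolute one.

For a single irreducible smooth complex representation $(\pi,V_\pi)$, the local character expansion of Howe and Harish-Chandra \cite{HC99} gives $\dim V_\pi^{K_n}\leq C_\pi q^{nd}$ (see also \cite{MeS12}). The coefficients of this expansion and its range of validity depend on $\pi$. It therefore gives no bound when $\pi$ varies with $n$, which is the situation met in counting automorphic forms along congruence towers. For general linear groups, where Whittaker models and a classification are available, uniform estimates have been obtained in \cite{MS19,La19,DGM25}. For an arbitrary group, the order of growth of the optimal bound in Bernstein's theorem has, to our knowledge, remained open. Our first result determines it.

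\begin{mainthm}\label{thm:A}
There is a constant $C\geq1$ such that, for every $n\geq1$,
$$
C^{-1}q^{nd}\leq\max_\pi\dim V_\pi^{K_n}\leq Cq^{nd},
$$
where $\pi$ runs over all irreducible smooth representations of $G$.
\end{mainthm}

There is a parallel problem for characters. For a compact Lie group, Weyl's formula bounds the values at a given regular element of all irreducible characters at once. No such formula is available for a general $p$-adic group. Kim, Shin and Templier conjectured that, for every regular semisimple element $\gamma$, the character $\Theta_\pi$ of a discrete series representation satisfies $\Theta_\pi(\gamma)/\deg(\pi)\to0$ as the formal degree $\deg(\pi)$ tends to infinity. They proved this, with a power saving, for the tame supercuspidal representations constructed by Yu \cite{KST16,KST20}. We show that the numerator is in fact bounded.

\begin{mainthm}\label{thm:B}
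Assume that $\G$ is semisimple, and let $Q\subset G$ be a compact set of regular semisimple elements. Then
$$
\sup_\pi\ \sup_{\gamma\in Q}\abs{\Theta_\pi(\gamma)}<\infty,
$$
where $\pi$ runs over all discrete series representations of $G$.
\end{mainthm}

Neither proof uses a construction of supercuspidal representations or a hypothesis on $p$. Characteristic zero is needed, and we do not track the dependence of the constants on $F$ or on $Q$.

Our starting point is the work of Houdayer and Morando on Nebbia's conjecture for groups acting on trees \cite{HM26}. The von Neumann algebras of the vertex and edge stabilizers are atomic, and the Plancherel traces of their minimal projections lie in a discrete group $\delta\mathbb Z$. They show that, when the group von Neumann algebra is amenable, this integrality forces the rank of an averaging projection to be at most its trace divided by $\delta$ \cite[Theorems~4.1 and~5.1]{HM26}. For the discrete series of a semisimple $p$-adic group, the same principle applied to the facet stabilizers of the building gives the bound $Cq^{n\dim\G}$, whose exponent is more than twice too large. We improve both terms of the quotient.
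\begin{enumerate}[\rm (1)]
\item \emph{Smaller traces.} We attach to $\pi$ a conjugation invariant subset $\Omega_\pi$ of the Lie algebra, which plays the role of an infinitesimal character. Only the part of the Plancherel trace carried by $\Omega_\pi$ has to be counted.
\item \emph{Stronger integrality.} The irreducible representations of a small pro-$p$ subgroup that occur in $\pi$ have large dimensions, in a way measured by $\Omega_\pi$. These dimensions are powers of $p$, so they have a large common divisor, and $\delta$ can be enlarged accordingly.
\end{enumerate}

To state the outcome, assume that $\G$ is semisimple, with Lie algebra $\g$. Fix a finite extension $E/F$ splitting all maximal $F$-tori of $\G$. It exists because these tori form finitely many conjugacy classes. The eigenvalues of $\ad X$ then lie in $E$ for every $X\in\g$. We say that two elements of $\g$ are in the same \emph{class} if their eigenvalues, counted with multiplicity, agree modulo $\fo_E$. For a class $\Omega$, put
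$$
D(\Omega)=\prod_\mu\max(1,\abs\mu)^{1/2},
$$
where $\mu$ runs over the eigenvalues of $\ad X$ for any $X\in\Omega$. This is a truncated form of the product over positive roots in Weyl's dimension formula. Small lattices, dual lattices and the measures are defined in Subsection~\ref{sub:orbit}; the last two depend on an additive character of $F$.

\begin{mainthm}\label{thm:C}
Assume that $\G$ is semisimple. For a suitable additive character of $F$, there are a constant $C\geq1$ and a map $\pi\mapsto\Omega_\pi$ from irreducible smooth representations to classes such that, for every discrete series representation $\pi$:
\begin{enumerate}[\rm (i)]
\item $\deg(\pi)\dim V_\pi^{\exp L}\leq\vol(\Omega_\pi\cap L^\perp)$ for every small lattice $L$;
\item $C^{-1}D(\Omega_\pi)\leq\deg(\pi)\leq C\,D(\Omega_\pi)$.
\end{enumerate}
\end{mainthm}

\subsection*{Outline of the proof}
Section~\ref{sec:inf} constructs $\Omega_\pi$. The tool is a convex function on a space of norms, which measures how far $\ad X$ is from having an orthogonal basis of eigenvectors. It yields an orthogonal decomposition of $V_\pi$ indexed by disjoint subsets of $\Omega_\pi$. Section~\ref{sec:deg} contains the integrality argument and proves Theorem~\ref{thm:C}. In Section~\ref{sec:adm}, we bound the volume in Theorem~\ref{thm:C}(i) by a multiple of $q^{nd}D(\Omega_\pi)$. The factor $D(\Omega_\pi)$ cancels against the formal degree, and Theorem~\ref{thm:A} follows. The same cancellation proves Theorem~\ref{thm:B} in Section~\ref{sec:char}.

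\subsection*{Origins of the ideas}
Besides \cite{HM26}, we draw on several earlier ideas. The integrality of formal degrees, with a denominator independent of the representation, goes back to Vign\'eras \cite{Vi90} and to Schneider and Stuhler \cite{SS97}. The use of the orbit method to compare the restrictions of a representation to different compact subgroups is due to Howe \cite{Ho77}, and Section~\ref{sec:char} is modeled on Harish-Chandra's descent at a semisimple element \cite{HC99}. Moy and Prasad found minimal types by optimizing over the building \cite{MP94}. Convexity in the building underlies the systems of idempotents in \cite{MeS10,BKV16}. In the tame case, Kim and Murnaghan attached Lie algebra elements to representations in order to expand their characters \cite{KM03}.

\section{Preliminaries}

\begin{center}
\emph{Except in Subsection~\ref{sub:proofA}, the group $\G$ is semisimple and nontrivial.}
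\end{center}

We refer to \cite{Re10} for the basic theory of smooth representations. The absolute value satisfies $\abs\varpi=q^{-1}$ and is extended to $E$. We put $N=\dim\g$ and write $gX$ for $\Ad(g)X$. The notation $a\ll b$ means that $a\leq Cb$, where $C$ does not depend on the representation, the level, or the class, type or Lie algebra element under consideration. We write $a\asymp b$ if $a\ll b\ll a$.

\subsection{The Plancherel trace}
On the convolution algebra $C_c^\infty(G)$, the Plancherel trace is $\tau(f)=f(1)$, so that $\tau(f^*f)=\norm f_2^2$. A \emph{projection} is a self-adjoint idempotent of this algebra. If $\pi$ is in the discrete series, the Schur orthogonality relations and Bessel's inequality give
\begin{equation}\label{eq:schur}
\int_G\abs{\Tr(\pi(g)A)}^2\,dg=\frac{\norm A_{\rm HS}^2}{\deg(\pi)},
\qquad
\deg(\pi)\norm{\pi(f)}_{\rm HS}^2\leq\tau(f^*f),
\end{equation}
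for every finite rank operator $A$ and every $f\in C_c^\infty(G)$. In particular, $\deg(\pi)\rank\pi(e)\leq\tau(e)$ for every projection $e$.

\subsection{The orbit method}\label{sub:orbit}
Let $B$ be the Killing form and $\psi$ a nontrivial additive character of $F$, to be chosen in Subsection~\ref{sub:pointed}. We give $\g$ the self-dual measure for $\psi\circ B$. For an $\fo$-lattice $L\subset\g$, put
$$
L^\perp=\{X\in\g\mid\psi(B(X,Z))=1\text{ for all }Z\in L\}.
$$

Let $\Lambda_0=\g\cap\mathrm M_m(\fo)$. We call $L$ \emph{small} if $[L,L]\subset p^4L$ and $L$ is contained in a $G$-conjugate of $p^4\Lambda_0$. Smallness is preserved by conjugation, by finite intersections and by multiplication by $\varpi$, and every lattice has a small multiple. If $L$ is small, then
$$
K_L=\exp L\qquad\text{and}\qquad\wK_L=\exp(p^{-1}L)
$$
are uniform pro-$p$ groups, $K_L$ is normal of index $\abs p^{-N}$ in $\wK_L$, and $\exp$ is a bijection preserving Haar measures \cite{DDMS}. Moreover $K_L\cap K_{L'}=K_{L\cap L'}$. We normalize the measure on $G$ by $\vol(K_L)=\vol(L)$.

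\begin{The}[{\cite{Ho77}; see \cite[\S17]{HC99} and \cite{BS08}}]\label{thm:howe}
Let $L$ be small. The map $f\mapsto f\circ\exp$ is an isomorphism of convolution algebras from the locally constant functions on $K_L$ onto the locally constant functions on $L$, when on both sides we only consider functions invariant under conjugation by $\wK_L$.
\end{The}

The larger group $\wK_L$ is only needed for $p=2$.

A compact set $S\subset\g$ is \emph{$L$-saturated} if it is stable under $\wK_L$ and under translation by $L^\perp$. It is \emph{saturated} if this holds for some small $L$. The minimal nonempty $L$-saturated sets $\wK_L(X+L^\perp)$ are called \emph{$L$-types}. They partition $\g$ into compact open sets.

The Fourier transform of an $L$-saturated set $S$ is supported in $L$. We define a function $e_S$ on $G$, supported in $K_L$, by
$$
e_S(\exp Z)=\int_S\psi(B(X,Z))\,dX.
$$
It does not depend on $L$, and $ge_Sg^{-1}=e_{gS}$. By Theorem~\ref{thm:howe}, $e_S$ is a central projection of $C^\infty(K_L)$. The averaging projection of $K_L$ is $e_{L^\perp}$. Every smooth representation $(\pi,V)$ is the direct sum of the spaces $\pi(e_\cO)V$, where $\cO$ runs over the $L$-types.

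\begin{Lem}\label{lem:trace}
If $S$ and $S'$ are saturated, possibly for different lattices, then $\tau(e_Se_{S'})=\vol(S\cap S')$. Consequently, $e_Se_{S'}=0$ if $S\cap S'=\varnothing$, and $e_{S'}e_S=e_S$ if $S\subset S'$.
\end{Lem}

\begin{proof}
The integral $\tau(e_Se_{S'})=\int e_S\overline{e_{S'}}$ is taken over $K_{L\cap L'}$, so the first assertion is the Plancherel formula on $\g$. For the others, note that $\norm{e_Se_{S'}}_2^2=\tau(e_Se_{S'})$ and $\norm{e_S-e_{S'}e_S}_2^2=\tau(e_S)-\tau(e_Se_{S'})$.
\end{proof}

\subsection{The space of norms}
Let $W=\g\otimes_FE$, and let $\cN$ be the set of ultrametric norms on the $E$-vector space $W$. A basis $(w_i)$ is \emph{orthogonal} for $y\in\cN$ if $\norm{\sum a_iw_i}_y=\max\abs{a_i}\norm{w_i}_y$. Any two norms have a common orthogonal basis, and $\cN$ is the extended Bruhat--Tits building of $\GL(W)$ \cite{GI63,BT84}. It is a proper CAT(0) space, in which the norms having a given orthogonal basis form a Euclidean flat with coordinates $\log\norm{w_i}_y$. The group $G$ acts on $\cN$ by isometries through $\Ad$.

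For $A\in\End(W)$ with eigenvalues $\mu_1,\dots,\mu_N$ and for $y\in\cN$, put
$$
\sM(A)=\prod_i\max(1,\abs{\mu_i}),\qquad
\sM_y(A)=\max_{0\leq k\leq N}\norm{\wedge^kA}_y,
$$
where $\norm\cdot_y$ is the operator norm. Thus $D(\Omega)^2=\sM(\ad X)$ for $X\in\Omega$.

\begin{Lem}\label{lem:M}
Let $A,A'\in\End(W)$ and $y\in\cN$.
\begin{enumerate}[\rm (i)]
\item $\sM_y(A)\geq\sM(A)$, with equality if $y$ has an orthogonal basis of eigenvectors of $A$.
\item $\sM_y(A+A')\leq\max(1,\norm{A'}_y)^N\sM_y(A)$. In particular, $\sM_y(A+A')=\sM_y(A)$ if $\norm{A'}_y\leq1$.
\item The functions $y\mapsto\log\sM_y(A)$ and, for $A\neq0$, $y\mapsto\log\norm A_y$ are convex and Lipschitz, with a constant depending only on $N$.
\end{enumerate}
\end{Lem}

\begin{proof}
In an orthogonal basis,
$$
\norm{\wedge^kA}_y=\max_{\abs I=\abs J=k}\ \abs{\det A_{I,J}}\prod_{i\in I}\norm{w_i}_y\prod_{j\in J}\norm{w_j}_y^{-1}.
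$$
On a flat, the logarithm of this expression is a maximum of affine functions, which gives (iii). Expanding the minors of a sum gives (ii). For (i), the products of $k$ eigenvalues of $A$ are the eigenvalues of $\wedge^kA$.
\end{proof}

\begin{Lem}\label{lem:size}
Fix a small lattice $L$ and a bounded subset of $\cN$. Let $y$ belong to this subset, let $\cO$ be an $L$-type, let $X\in\cO$, and let $\sigma$ be an irreducible representation of $K_L$ with $\sigma(e_\cO)\neq0$. Then
$$
(\dim\sigma)^2\asymp\vol(\cO)\asymp\sM_y(\ad X).
$$
\end{Lem}

\begin{proof}
By Theorem~\ref{thm:howe}, $e_\cO$ is minimal among the $\wK_L$-invariant idempotents. The representations $\sigma$ in question therefore form one $\wK_L$-orbit, with at most $\abs p^{-N}$ elements. The central projection of $\sigma$ has trace $(\dim\sigma)^2/\vol(L)$, while $\tau(e_\cO)=\vol(\cO)$. This proves the first estimate.

Put $u(t)=(e^t-1)/t$. For $Z\in L$, we have
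\begin{equation}\label{eq:u}
\exp(Z)X-X=u(\ad Z)[Z,X].
\end{equation}
Since $[Z,L^\perp]\subset p^4L^\perp$, the operator $u(\ad Z)$ is an automorphism of $L^\perp$. Hence the stabilizer of $X+L^\perp$ in $K_L$ is the image under $\exp$ of $\{Z\in L\mid[Z,X]\in L^\perp\}$. It follows that
$$
\vol(\cO)\asymp\bigl[\ad X(L)+L^\perp:L^\perp\bigr]\asymp\bigl[\ad X(L)+L:L\bigr].
$$
By the elementary divisor theorem, the last index is $\sM_{y'}(\ad X)$, where $y'$ is the norm with unit ball $L\otimes\fo_E$. We conclude by Lemma~\ref{lem:M}(iii).
\end{proof}

\section{From convexity to infinitesimal characters}\label{sec:inf}

This section attaches a class to each irreducible representation.

\begin{Prop}\label{prop:inf}
For a suitable $\psi$, every irreducible smooth representation $(\pi,V)$ of $G$ admits a class $\Omega_\pi$ with the following properties.
\begin{enumerate}[\rm (i)]
\item Every saturated set $S$ with $\pi(e_S)\neq0$ meets $\Omega_\pi$.
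\item There are pairwise disjoint saturated sets $\cO_i\subset\Omega_\pi$ such that $V=\bigoplus_i\pi(e_{\cO_i})V$.
\end{enumerate}
\end{Prop}

The difficulty is that the eigenvalues of $\ad X$ can be very sensitive to perturbations, so that a type may meet many classes. We first single out the types for which this does not happen.

\subsection{Departure from normality}
For $y\in\cN$ and $X\in\g$, put
$$
\nu(y,X)=\sum_{\lambda\in E/\fo_E}\log\frac{\sM_y(\ad X-\lambda)}{\sM(\ad X-\lambda)}.
$$
By Lemma~\ref{lem:M}, each term is well defined and nonnegative. It vanishes when $\abs\lambda>\max(1,\norm{\ad X}_y)$, since the numerator and the denominator then equal $\abs\lambda^N$. The sum is therefore finite, locally uniformly in $y$. Hence $\nu(\cdot,X)$ is continuous, convex and nonnegative. We also have $\nu(gy,gX)=\nu(y,X)$ for $g\in G$.

We say that $y$ is \emph{adapted} to a Cartan subalgebra $\ft\subset\g$ if it has an orthogonal basis of common eigenvectors of $\ad\ft$. In this case, for every $X\in\ft$, we have $\nu(y,X)=0$, and $\norm{\ad X}_y$ is the spectral radius of $\ad X$.

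\begin{Lem}\label{lem:stable}
Let $X,Z\in\g$ with $\norm{\ad Z}_y\leq1$. Then $\nu(y,X+Z)=\nu(y,X)$. If this value is zero, then $X$ and $X+Z$ are in the same class.
\end{Lem}

\begin{proof}
Let $I=\{\lambda\in E\mid\abs\lambda\leq\max(1,\norm{\ad X}_y)\}$. It contains the eigenvalues of $\ad X$ and of $\ad(X+Z)$. Translation by an eigenvalue permutes $I/\fo_E$, so
$$
\nu(y,X)=\sum_{\lambda\in I/\fo_E}\Bigl(\log\sM_y(\ad X-\lambda)-N\log\max(1,\abs\lambda)\Bigr),
$$
and likewise for $X+Z$. The first assertion follows from Lemma~\ref{lem:M}(ii).

Assume that both values are zero. Then all their terms vanish, and so $\sM(\ad X-\lambda)=\sM(\ad(X+Z)-\lambda)$ for every $\lambda$. Let $f$ be the difference of the two eigenvalue multiplicity functions on $E/\fo_E$. It has finite support and sum zero, and
$$
\sum_\mu f(\mu)\log\max(1,\abs{\mu-\lambda})=0\qquad\text{for all }\lambda.
$$
Put $I_k=\varpi_E^{-k}\fo_E$. Up to a positive factor, $\log\max(1,\abs x)$ is the number of $k\geq0$ with $x\notin I_k$. Multiplying the last identity by $f(\lambda)$ and summing over $\lambda$, we obtain
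$$
\sum_{k\geq0}\ \sum_{J\in E/I_k}\Bigl(\sum_{\lambda\in J/\fo_E}f(\lambda)\Bigr)^2=0.
$$
The terms with $k=0$ show that $f=0$.
\end{proof}

\subsection{Pointed types}\label{sub:pointed}

\begin{Lem}\label{lem:Y}
There is a closed convex $G$-invariant subset $Y\subset\cN$, of the form $Y=GY_0$ with $Y_0$ compact, which contains a norm adapted to each Cartan subalgebra of $\g$.
\end{Lem}

\begin{proof}
The Moy--Prasad filtration \cite{MP94} attaches to each point of the Bruhat--Tits building $\cB$ of $G$ a norm on $\g$, hence on $W$. The resulting map $\cB\to\cN$ is equivariant, and it sends each apartment affinely into a flat. Its image is therefore convex, and $G$ acts cocompactly on it. The same holds for the closed $R$-neighborhood $Y$ of this image, because $\cN$ is a proper CAT(0) space. Each Cartan subalgebra splits over $E$ and so has an adapted norm. There are finitely many up to conjugacy, so any large enough $R$ will do.
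\end{proof}

For $y\in Y$, the set $\Lambda_y=\{Z\in\g\mid\norm{\ad Z}_y\leq1\}$ is a lattice stable under the bracket. It depends equivariantly on $y$, and takes finitely many values when $y$ stays bounded. We now make two choices, uniformly in $y$ by cocompactness.

First, we fix $s$ so large that $L_y=\varpi^s\Lambda_y$ is small and that $\wK_{L_y}$ fixes every $y'$ with $\dist(y,y')\leq2$. This is possible since $g$ fixes $y'$ as soon as $\norm{\Ad g-1}_{y'}<1$.

Second, we fix $\psi$ such that $\norm{\ad Z}_{y'}\leq1$ whenever $Z\in L_y^\perp$ and $\dist(y,y')\leq2$. This is possible since replacing $\psi$ by $\psi(\varpi^{-k}\,\cdot\,)$ multiplies all dual lattices by $\varpi^k$.

A \emph{pointed type} is a pair $(y,\cO)$, where $y\in Y$ and $\cO$ is an $L_y$-type. By our choices and Lemma~\ref{lem:stable}, if $\dist(y,y')\leq2$, then
\begin{equation}\label{eq:local}
\nu(y',X)\ \text{ and }\ \max(1,\norm{\ad X}_{y'})\ \text{ do not depend on }X\in\cO.
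\end{equation}
We call $(y,\cO)$ \emph{normal} if $\nu(y,X)=0$ for $X\in\cO$. In that case $\cO$ is contained in a single class, again by Lemma~\ref{lem:stable}.

We say that $(y,\cO)$ \emph{occurs} in a smooth representation $(\pi,V)$ if $\pi(e_\cO)\neq0$. For any $y'\in Y$, Lemma~\ref{lem:trace} gives
\begin{equation}\label{eq:push}
\pi(e_\cO)V\subset\sum_{\cO'}\pi(e_{\cO'})V,
\end{equation}
where $\cO'$ runs over the finitely many $L_{y'}$-types meeting $\cO$.

\begin{Lem}\label{lem:normal}
Some normal pointed type occurs in every nonzero smooth representation.
\end{Lem}

\begin{proof}
For $R\geq1$, consider the occurring pointed types $(y,\cO)$ such that $\norm{\ad X}_y\leq R$ on $\cO$. They form a $G$-invariant family, which is nonempty for large $R$. Let $\nu_0$ be the infimum of $\nu(y,X)$ over this family, and choose a minimizing sequence $(y_k,\cO_k)$ with $y_k\in Y_0$. Only finitely many lattices $L_{y_k}$ and sets $\cO_k$ are possible. We may therefore assume that $\cO_k=\cO$ is constant and that $y_k\to y$, with $\dist(y_k,y)\leq1$.

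Choose a regular semisimple element $X$ in the open set $\cO$. By continuity, $\nu(y,X)=\nu_0$ and $\norm{\ad X}_y\leq R$. Let $z\in Y$ be adapted to the Cartan subalgebra containing $X$. Then $\nu(z,X)=0$ and $\norm{\ad X}_z\leq R$.

If $\nu_0=0$, put $y'=y$. Otherwise, choose $y'\neq y$ on the geodesic $[y,z]$ with $\dist(y,y')\leq1$, so that $\nu(y',X)<\nu_0$ by convexity. In both cases $\norm{\ad X}_{y'}\leq R$. By \eqref{eq:push}, there is an occurring pointed type $(y',\cO')$ with $\cO'\cap\cO\neq\varnothing$. Apply \eqref{eq:local} to $(y_k,\cO)$ and then to $(y',\cO')$. We find that $(y',\cO')$ belongs to our family, and that $\nu(y',\cdot)$ equals $\nu(y',X)$ on $\cO'$. This excludes $\nu_0>0$, and shows that $(y',\cO')$ is normal.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:inf}}
By Lemma~\ref{lem:normal}, a normal pointed type $(y_*,\cO_*)$ occurs in $\pi$. Let $\Omega_\pi$ be the class containing $\cO_*$. By irreducibility,
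\begin{equation}\label{eq:span}
V=\sum_{g\in G}\pi(e_{g\cO_*})V.
\end{equation}
If $\pi(e_S)\neq0$, then $e_Se_{g\cO_*}\neq0$ for some $g$. By Lemma~\ref{lem:trace}, $S$ meets $g\cO_*\subset\Omega_\pi$. This proves (i). It also shows that $\cO\subset\Omega_\pi$ for every normal pointed type $(y,\cO)$ occurring in $\pi$.

For (ii), fix $o\in Y$. For $X\in\g$, the set $Y(X)=\{y\in Y\mid\nu(y,X)=0\}$ is closed and convex. When it is nonempty, let $y(X)$ be its unique point nearest to $o$. By convexity, $y(X)$ is the only local minimum of $\dist(o,\cdot)$ on $Y(X)$.

Call a normal pointed type $(y,\cO)$ \emph{critical} if $y(X)=y$ for some $X\in\cO$. By \eqref{eq:local}, the intersection of $Y(X)$ with the ball of radius $2$ about $y$ does not depend on $X\in\cO$. Hence $y(X)=y$ for all $X\in\cO$. As a result, distinct critical types have disjoint underlying sets.

We claim that, for every normal $(y,\cO)$, the space $\pi(e_\cO)V$ is contained in the sum of the spaces $\pi(e_{\cO'})V$ over the critical types $(y',\cO')$. We argue by induction on the integer part of $\dist(o,y)^2$. Choose $X\in\cO$ and put $\ell=\dist(y,y(X))$.

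If $\ell\leq1$, apply \eqref{eq:push} with $y'=y(X)$. For $X'\in\cO\cap\cO'$, the sets $Y(X')$ and $Y(X)$ agree near $y'$. Thus $y(X')=y'$, and $(y',\cO')$ is critical.

If $\ell>1$, let $\xi\colon[0,\ell]\to Y(X)$ be the geodesic from $y(X)$ to $y$, and put $f(t)=\dist(o,\xi(t))^2$. In a CAT(0) space, $f(t)-t^2$ is convex. Its right derivative at $0$ is nonnegative, so it is nondecreasing. Therefore $f(\ell-1)\leq f(\ell)-1$. Apply \eqref{eq:push} with $y'=\xi(\ell-1)$. By \eqref{eq:local}, all the resulting pointed types $(y',\cO')$ are normal, and the induction hypothesis applies to them. This proves the claim.

By \eqref{eq:span} and the claim, $V$ is the sum of the spaces $\pi(e_\cO)V$ over the critical types occurring in $\pi$. These types are pairwise disjoint subsets of $\Omega_\pi$, and the sum is direct by Lemma~\ref{lem:trace}.\qed

\section{From integrality to formal degrees}\label{sec:deg}

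We now prove Theorem~\ref{thm:C}, with $\psi$ and $\Omega_\pi$ as in Section~\ref{sec:inf}. The integrality comes from the following formula.

\begin{The}[{\cite[\S III.4]{SS97}, \cite{Me06}}]\label{thm:SS}
Let $(\pi,V)$ be a discrete series representation of $G$. Let $\cF$ run over representatives of the finitely many $G$-orbits of facets of $\cB$, and let $G_\cF$ be the stabilizer of $\cF$. Let $U_\cF$ be the open normal subgroup of $G_\cF$ of level $r$ in the Schneider--Stuhler filtration. For all large $r$,
$$
\deg(\pi)=\sum_\cF(-1)^{\dim\cF}\,\frac{\dim V^{U_\cF}}{\vol(G_\cF)}.
$$
\end{The}

Each quotient is the Plancherel trace of a projection in the atomic von Neumann algebra of the compact group $G_\cF$. When $\cB$ is a tree, these are the traces whose integrality is used in \cite{HM26}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $(\pi,V)$ be in the discrete series.

\smallskip\noindent\textbf{The trace bound.}
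Let $U=\exp L$, with averaging projection $e_{L^\perp}$. The projections $\pi(e_{\cO_i})$ of Proposition~\ref{prop:inf}(ii) are pairwise orthogonal, with sum $1$. By \eqref{eq:schur} and Lemma~\ref{lem:trace},
\begin{align*}
\deg(\pi)\dim V^U&=\sum_i\deg(\pi)\norm{\pi(e_{\cO_i}e_{L^\perp})}_{\rm HS}^2\\
&\leq\sum_i\vol(\cO_i\cap L^\perp)\leq\vol(\Omega_\pi\cap L^\perp).
\end{align*}

\smallskip\noindent\textbf{The lower bound on the degree.}
Fix, independently of $\pi$, a small lattice $L$ such that $K_L$ is contained in each of the finitely many groups $G_\cF$. Let $b$ be the least common multiple of the indices $[G_\cF:K_L]$.

Among the irreducible representations of $K_L$ occurring in $V$, let $\sigma$ have the least dimension. Since $K_L$ is a pro-$p$ group, all these dimensions are powers of $p$, hence multiples of $\dim\sigma$. Each $V^{U_\cF}$ is stable under $K_L$, so its dimension is a multiple of $\dim\sigma$. Theorem~\ref{thm:SS} gives
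$$
\deg(\pi)\in\frac{\dim\sigma}{b\vol(L)}\,\mathbb Z.
$$
As $\deg(\pi)$ is positive, we get $\deg(\pi)\gg\dim\sigma$.

Let $\cO$ be the $L$-type with $\sigma(e_\cO)\neq0$. By Proposition~\ref{prop:inf}(i), it contains some $X\in\Omega_\pi$. For a fixed $y\in\cN$, Lemmas~\ref{lem:size} and~\ref{lem:M}(i) give
$$
(\dim\sigma)^2\gg\sM_y(\ad X)\geq\sM(\ad X)=D(\Omega_\pi)^2.
$$

\smallskip\noindent\textbf{The upper bound on the degree.}
By Lemma~\ref{lem:normal}, a normal pointed type $(y,\cO)$ occurs in $\pi$, and we may take $y\in Y_0$. Then $L_y$ lies in a fixed finite set of lattices. For $X\in\cO\subset\Omega_\pi$, we have $\sM_y(\ad X)=D(\Omega_\pi)^2$. Lemma~\ref{lem:size} gives $\rank\pi(e_\cO)\gg D(\Omega_\pi)$ and $\tau(e_\cO)\ll D(\Omega_\pi)^2$. By \eqref{eq:schur}, $\deg(\pi)\ll D(\Omega_\pi)$.
\end{proof}

\section{From formal degrees to uniform admissibility}\label{sec:adm}

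The proof of Theorem~\ref{thm:A} reduces to the following case.

\begin{Prop}\label{prop:ds}
For every discrete series representation $\pi$ of the semisimple group $G$ and every $n\geq1$, we have $\dim V_\pi^{K_n}\ll q^{nd}$.
\end{Prop}

\subsection{The volume of a class}
Put $\eta(X)=\prod_\alpha\alpha(X)$ for $X$ in a Cartan subalgebra $\ft$, the product being over the $2d$ absolute roots. Let $T\subset G$ be the corresponding torus. We use Harish-Chandra's theorem on the boundedness of normalized orbital integrals \cite[Theorem~13]{HC70}: for every $f\in C_c^\infty(\g)$,
\begin{equation}\label{eq:HC}
\sup_{X\in\ft,\ \eta(X)\neq0}\ \abs{\eta(X)}^{1/2}\int_{G/T}\abs{f(gX)}\,d\dot g<\infty.
\end{equation}

\begin{Lem}\label{lem:volume}
Fix a lattice $\Lambda\subset\g$. For every class $\Omega$ and every $n\in\mathbb Z$,
$$
\vol(\Omega\cap\varpi^{-n}\Lambda)\ll q^{nd}D(\Omega).
$$
\end{Lem}

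\begin{proof}
Apply \eqref{eq:HC} to the indicator function of $\Lambda$ at the point $\varpi^nX$. Since $\eta$ is homogeneous of degree $2d$, we get
$$
\int_{G/T}1_{\varpi^{-n}\Lambda}(gX)\,d\dot g\ll q^{nd}\abs{\eta(X)}^{-1/2}.
$$
The Weyl integration formula then gives
$$
\vol(\Omega\cap\varpi^{-n}\Lambda)\ll q^{nd}\sum_\ft\int_{\ft\cap\Omega}\abs{\eta(X)}^{1/2}\,dX,
$$
where $\ft$ runs over representatives of the conjugacy classes of Cartan subalgebras. The integrand is at most $D(\Omega)$. For $X\in\ft\cap\Omega$, each $\alpha(X)$ takes one of at most $N$ values modulo $\fo_E$. Hence $\ft\cap\Omega$ is covered by $N^{2d}$ cosets of the lattice
\begin{equation}\label{eq:t0}
\ft_0=\{H\in\ft\mid\abs{\alpha(H)}\leq1\text{ for all roots }\alpha\},
\end{equation}
and its volume is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ds}]
Since $\dim V_\pi^{K_n}$ is nondecreasing in $n$, we may assume that $\varpi^n\in p^4\fo$. Then $\varpi^n\Lambda_0$ is small and $K_n=\exp(\varpi^n\Lambda_0)$. Theorem~\ref{thm:C} and Lemma~\ref{lem:volume} give
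$$
\dim V_\pi^{K_n}\leq\frac{\vol(\Omega_\pi\cap\varpi^{-n}\Lambda_0^\perp)}{\deg(\pi)}\ll\frac{q^{nd}D(\Omega_\pi)}{D(\Omega_\pi)}=q^{nd}.\qedhere
$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sub:proofA}
Now $\G$ is any connected reductive group. If it is a torus, then $d=0$ and all irreducible representations are characters, so we exclude this case from Steps~1 and~3. Let $G'$ be the group of $F$-points of the derived group. Fix $n_0$ with $\varpi^{n_0}\in p^4\fo$. It suffices to treat $n\geq n_0$.

\smallskip\noindent\textbf{Step 1: supercuspidal representations.}
If $Z$ is the center of $G$, then $ZG'$ is an open normal subgroup of finite index. The center acts by scalars in an irreducible representation $\pi$. Hence $\pi|_{G'}$ is a direct sum of at most $[G:ZG']$ irreducible representations. If $\pi$ is supercuspidal, these have compactly supported matrix coefficients, so they belong to the discrete series. Proposition~\ref{prop:ds} gives
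$$
\dim V_\pi^{K_n}\leq\dim V_\pi^{K_n\cap G'}\ll q^{nd}.
$$

\smallskip\noindent\textbf{Step 2: parabolic induction.}
Every irreducible smooth $\pi$ embeds in $\Ind_P^G\rho$. Here $P$ is one of finitely many standard parabolic subgroups, and $\rho$ is an irreducible supercuspidal representation of a fixed Levi factor $M$ of $P$. Let $d_M$ be the analogue of $d$ for $M$, so that $d=d_M+\dim G/P$. We have
$$
\dim V_\pi^{K_n}\leq\sum_{g\in P\backslash G/K_n}\dim V_\rho^{M\cap gK_ng^{-1}}.
$$
As $P\backslash G$ is compact, the representatives $g$ can be taken in a fixed compact set. Then $gK_ng^{-1}\supset K_{n+c}$ for a constant $c$, and each term is $\ll q^{nd_M}$ by Step~1 applied to $M$.

There are finitely many double cosets $PgK_{n_0}$. Since $K_n$ is normal in $K_{n_0}$, the number of $(P,K_n)$-double cosets in each of them is
$$
\frac{[K_{n_0}:K_n]}{[K_{n_0}\cap g^{-1}Pg:K_n\cap g^{-1}Pg]}=q^{(n-n_0)\dim G/P}.
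$$
Thus $\dim V_\pi^{K_n}\ll q^{nd}$.

\smallskip\noindent\textbf{Step 3: the lower bound.}
In the Lie algebra of $G'$, consider the small lattice $L$ with $K_L=K_{n_0}\cap G'$. Fix a regular semisimple $X_0\in L^\perp$, and let $\cO$ be the $L$-type of $X=\varpi^{n_0-n}X_0$. Let $\sigma$ be an irreducible representation of $K_L$ with $\sigma(e_\cO)\neq0$. Since $\cO\subset(\varpi^{n-n_0}L)^\perp$, it is trivial on $K_n\cap G'$. By Lemmas~\ref{lem:size} and~\ref{lem:M}(i),
$$
(\dim\sigma)^2\gg\sM(\ad X)\geq\abs{\eta(X)}\gg q^{2nd}.
$$
Choose an irreducible representation $\sigma'$ of the finite group $K_{n_0}/K_n$ whose restriction contains $\sigma$. The representation of $G$ compactly induced from $\sigma'$ is finitely generated, so it has an irreducible quotient $\pi$. By Frobenius reciprocity, $\dim V_\pi^{K_n}\geq\dim\sigma'\gg q^{nd}$.\qed

\section{From formal degrees to character bounds}\label{sec:char}

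We return to semisimple groups. Theorem~\ref{thm:B} follows by compactness from its local form.

\begin{Prop}\label{prop:char}
Every regular semisimple element $\gamma\in G$ has a neighborhood on which the discrete series characters are uniformly bounded.
\end{Prop}

We expand $\Theta_\pi$ in a Fourier series along the centralizer of $\gamma$. Only boundedly many frequencies appear, and each coefficient is bounded by Theorem~\ref{thm:C}(ii). Throughout this section, constants may depend on $\gamma$.

\subsection{Tubes around a Cartan subalgebra}
Let $T$ be the group of $F$-points of the connected centralizer of $\gamma$. Write $\g=\ft\oplus\fs$, where $\ft$ is the Lie algebra of $T$ and $\fs=[\g,\ft]$ is its orthogonal complement. Subscripts $\ft$ and $\fs$ denote components. Fix a small lattice $\Lambda=\Lambda_\ft\oplus\Lambda_\fs$, and a compact open subgroup $T_0\subset T$ such that $\Ad(\gamma t)-1$ is invertible on $\fs$ for all $t\in T_0$.

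There is an integer $c$, with $\varpi^c\in p\fo$, such that the following holds for all $t\in T_0$.
\begin{enumerate}[\rm (a)]
\item $(\Ad(\gamma t)^{-1}-1)^{-1}$ maps $\Lambda^\perp\cap\fs$ into $\varpi^{-c}\Lambda^\perp$.
\item For all large $k$, independently of $t$, every element of $\gamma t\exp(p^{-1}\varpi^k\Lambda)$ is conjugate under $\exp(\varpi^{k-c}\Lambda)$ to an element of $\gamma T_0$.
\end{enumerate}
The first property follows from the compactness of $T_0$. The second is the inverse function theorem, with parameter $t$, for the map
$$
(Z,H)\longmapsto\exp(Z)\,\gamma t\exp(H)\exp(-Z)
$$
on a neighborhood of $0$ in $\fs\times\ft$.

Put $L=\varpi^i\Lambda$, and let $\abs\cdot_*$ be the norm on $\g$ with unit ball $L^\perp$. The decomposition $\ft\oplus\fs$ is orthogonal for this norm, and the associated operator norm does not depend on $i$. We take $i$ so large that (b) holds for $k\geq i$, that $\varpi^{-c}L$ is small, that $\exp(p^{-1}L_\ft)\subset T_0$, and that $\abs{\ad Z}_*\leq\abs p^2q^{-2c-1}$ for $Z\in L$. For $j\geq0$, put
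$$
L_j=L_\ft\oplus\varpi^jL_\fs,\qquad G_j=\exp(\varpi^{j-c}L).
$$
The lattice $L_j$ is small, and $L_j^\perp=\{X\mid\abs{X_\ft}_*\leq1,\ \abs{X_\fs}_*\leq q^j\}$. The Campbell--Hausdorff formula gives
\begin{equation}\label{eq:factor}
\wK_{L_j}\subset\exp(p^{-1}L_\ft)\exp(p^{-1}\varpi^jL)\subset\exp(p^{-1}L_\ft)\,G_j.
\end{equation}
By the choice of $i$,
\begin{equation}\label{eq:eps}
\abs{\ad Z}_*\leq\abs p^2q^{-j-c-1}\qquad\text{for }Z\in\varpi^{j-c}L.
\end{equation}
In particular, $G_j$ preserves $L_j^\perp$ and $L_{j+c}^\perp$.

For $H\in\ft$, define the \emph{tube}
$$
S_j(H)=G_j\bigl(H+L_{j+c}^\perp\bigr).
$$
It only depends on $H$ modulo $L^\perp\cap\ft$. It is $L_j$-saturated by \eqref{eq:factor}, since $\exp(p^{-1}L_\ft)$ normalizes $G_j$ and preserves $H+L_{j+c}^\perp$.

\begin{Lem}\label{lem:tube}
Let $j\geq0$.
\begin{enumerate}[\rm (i)]
\item An $L_j$-type $\cO$ with $\cO\cap\gamma\cO\neq\varnothing$ is contained in some tube $S_j(H)$.
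\item If $S_j(H)$ meets $S_{j+1}(H')$, then $H-H'\in L^\perp$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Let $X\in\cO\cap\gamma\cO$. Then $X=\gamma k(X+Z)$ with $k\in\wK_{L_j}$ and $Z\in L_j^\perp$. By \eqref{eq:factor} and (b), we can write $\gamma k=g\gamma tg^{-1}$ with $g\in G_j$ and $t\in T_0$. The element $X'=g^{-1}X$ satisfies
$$
(\Ad(\gamma t)^{-1}-1)X'=g^{-1}Z\in L_j^\perp.
$$
By (a), $\abs{X'_\fs}_*\leq q^{j+c}$. Hence $X\in S_j(X'_\ft)$, and this saturated set contains $\cO$.

(ii) There are $X\in H+L_{j+c}^\perp$, $X'\in H'+L_{j+c+1}^\perp$ and $Z\in\varpi^{j-c}L$ with $X'=\exp(Z)X$. Put $A=[Z,X]$. Since $[Z,X_\ft]\in\fs$, we have $A_\ft=[Z,X_\fs]_\ft$, and \eqref{eq:eps} gives $\abs{A_\ft}_*\leq1$. By \eqref{eq:u} and \eqref{eq:eps},
$$
X'-X=A+A',\qquad\abs{A'}_*\leq\abs p^{-1}\abs{\ad Z}_*\abs A_*\leq q^{-j-c-1}\abs A_*.
$$
If $\abs A_*>1$, then $\abs A_*=\abs{A_\fs}_*=\abs{(X'-X)_\fs}_*\leq q^{j+c+1}$. In all cases, therefore, $\abs{A'}_*\leq1$. Thus $\abs{(X'-X)_\ft}_*\leq1$, as required.
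\end{proof}

\subsection{Fourier coefficients of a character}
Put $T_1=\exp L_\ft$. Its characters are the functions $\theta_H(\exp Z)=\psi(B(H,Z))$, for $H\in\ft/(L^\perp\cap\ft)$. Let $\pi$ be an irreducible smooth representation. Its character is locally constant on the regular set \cite{HC99}, which contains $\gamma T_1$. We therefore have a finite expansion
$$
\Theta_\pi(\gamma t)=\sum_Ha_H\,\theta_H(t)^{-1},\qquad t\in T_1.
$$

\begin{Lem}\label{lem:coefficient}
For every $H\in\ft$ and $t\in T_1$,
$$
a_H\,\theta_H(t)^{-1}=\Tr\bigl(\pi(\gamma t)\pi(e_{S_0(H)})\bigr).
$$
\end{Lem}

\begin{proof}
Put $P_j=\pi(e_{S_j(H)})$. These projections have finite rank. We first show that $\Tr(\pi(\gamma t)P_j)$ does not depend on $j$.

Let $\{k,l\}=\{j,j+1\}$. Since $K_{L_{j+1}}\subset K_{L_j}$, the projection $P_k$ commutes with $\pi(e_\cO)$ for every $L_l$-type $\cO$. We have
$$
\Tr\bigl(\pi(\gamma t)P_k(1-P_l)\bigr)=\sum_\cO\Tr\bigl(\pi(e_\cO)\pi(\gamma t)\pi(e_\cO)P_k\bigr),
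$$
where $\cO$ runs over the $L_l$-types not contained in $S_l(H)$. Each term vanishes, for one of two reasons.

If $\cO\cap\gamma\cO=\varnothing$, then $\pi(e_\cO)\pi(\gamma t)\pi(e_\cO)=0$ by Lemma~\ref{lem:trace}, because $t\cO=\cO$. Otherwise, Lemma~\ref{lem:tube}(i) gives $\cO\subset S_l(H')$, and necessarily $H'-H\notin L^\perp$. By Lemma~\ref{lem:tube}(ii), $\cO$ is then disjoint from $S_k(H)$, so $\pi(e_\cO)P_k=0$. Hence
$$
\Tr(\pi(\gamma t)P_j)=\Tr(\pi(\gamma t)P_jP_{j+1})=\Tr(\pi(\gamma t)P_{j+1}).
$$

For large $j$, the group $G_j$ maps $H$ into $H+L^\perp$, so that $S_j(H)=H+L_{j+c}^\perp$. The function $e_{S_j(H)}$ is then supported on $K_{L_{j+c}}=T_1\exp(\varpi^{j+c}L)$, and its value on $t'\exp(\varpi^{j+c}L)$ is $\theta_H(t')/\vol(L_{j+c})$. Moreover, $\Theta_\pi$ is constant on each coset $\gamma t'\exp(\varpi^{j+c}L)$ with $t'\in T_1$. Thus $\Tr(\pi(\gamma t)P_j)$ is the average over $t'\in T_1$ of $\theta_H(t')\Theta_\pi(\gamma tt')$, which is $a_H\theta_H(t)^{-1}$.
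\end{proof}

\subsection{Proof of Proposition~\ref{prop:char}}
The set
$$
\mathcal U=\{k\gamma tk^{-1}\mid k\in K_L,\ t\in T_1\}
$$
is a compact neighborhood of $\gamma$, because $(k,t)\mapsto k\gamma tk^{-1}$ is a submersion. On this set, $\abs{\Theta_\pi}\leq\sum_H\abs{a_H}$. We bound this sum for $\pi$ in the discrete series. Fix a norm $y$ adapted to $\ft$, and an integer $k\geq0$ such that $\norm{\ad Z}_y\leq q^k$ for all $Z\in\varpi^{-c}L^\perp$.

\smallskip\noindent\textbf{The number of terms.}
Suppose that $a_H\neq0$. By Lemma~\ref{lem:coefficient} and Proposition~\ref{prop:inf}(i), the tube $S_0(H)$ meets $\Omega_\pi$. As $\Omega_\pi$ is invariant under conjugation, there is $X\in\Omega_\pi$ with $X-H\in\varpi^{-c}L^\perp$. Since $\nu(y,\varpi^kH)=0$, Lemma~\ref{lem:stable} shows that $\varpi^kH$ and $\varpi^kX$ are in the same class.

Each $\alpha(H)$ therefore lies in one of at most $N$ cosets of $\varpi^{-k}\fo_E$, which depend only on $\Omega_\pi$. So $H$ lies in one of at most $N^{2d}$ cosets of the lattice $\varpi^{-k}\ft_0$ of \eqref{eq:t0}. The number of nonzero coefficients is thus bounded. We also obtain
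\begin{equation}\label{eq:MH}
\sM_y(\ad H)=\sM(\ad H)\leq q^{kN}\sM(\ad\varpi^kX)\leq q^{kN}D(\Omega_\pi)^2.
\end{equation}

\smallskip\noindent\textbf{The size of each term.}
The tube $S_0(H)$ is covered by boundedly many types for the small lattice $\varpi^{-c}L$, each meeting $H+\varpi^{-c}L^\perp$. Lemma~\ref{lem:size}, Lemma~\ref{lem:M}(ii) and \eqref{eq:MH} give
$$
\vol(S_0(H))\ll D(\Omega_\pi)^2.
$$
The function $g\mapsto\Tr(\pi(g)\pi(e_{S_0(H)}))$ is invariant under conjugation by $K_L$. By Lemma~\ref{lem:coefficient}, its modulus on $\mathcal U$ is $\abs{a_H}$. Applying both parts of \eqref{eq:schur}, and then Theorem~\ref{thm:C}(ii), we conclude that
$$
\abs{a_H}^2\vol(\mathcal U)\leq\frac{\rank\pi(e_{S_0(H)})}{\deg(\pi)}\leq\frac{\vol(S_0(H))}{\deg(\pi)^2}\ll1.
$$
Hence $\sum_H\abs{a_H}$ is bounded independently of $\pi$.\qed

\begin{thebibliography}{DDMS99}

\bibitem[Be74]{Be74} I.\,N. Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal. Appl. \textbf{8} (1974), 91--93.

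\bibitem[BKV16]{BKV16} R. Bezrukavnikov, D. Kazhdan and Y. Varshavsky, \emph{On the depth $r$ Bernstein projector}, Selecta Math. \textbf{22} (2016), 2271--2311.

\bibitem[BS08]{BS08} M. Boyarchenko and M. Sabitova, \emph{The orbit method for profinite groups and a $p$-adic analogue of Brown's theorem}, Israel J. Math. \textbf{165} (2008), 67--91.

\bibitem[BT84]{BT84} F. Bruhat and J. Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local}, Bull. Soc. Math. France \textbf{112} (1984), 259--301.

\bibitem[DGM25]{DGM25} R. Dalal, M. Gerbelli-Gauthier and S. Marshall, \emph{Uniform bounds and uncertainty for asymptotics of representations of $p$-adic $\GL_N$}, preprint, 2025.

\bibitem[DDMS99]{DDMS} J.\,D. Dixon, M.\,P.\,F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem[GI63]{GI63} O. Goldman and N. Iwahori, \emph{The space of $p$-adic norms}, Acta Math. \textbf{109} (1963), 137--177.

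\bibitem[HC70]{HC70} Harish-Chandra, \emph{Harmonic analysis on reductive $p$-adic groups}, notes by G. van Dijk, Lecture Notes in Math. 162, Springer, 1970.

\bibitem[HC99]{HC99} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S. DeBacker and P.\,J. Sally, Jr., University Lecture Series 16, Amer. Math. Soc., 1999.

\bibitem[HM26]{HM26} C. Houdayer and B. Morando, \emph{The type I conjecture for locally compact groups acting on trees}, arXiv:2611.34793.

\bibitem[Ho77]{Ho77} R. Howe, \emph{Kirillov theory for compact $p$-adic groups}, Pacific J. Math. \textbf{73} (1977), 365--381.

\bibitem[KM03]{KM03} J.-L. Kim and F. Murnaghan, \emph{Character expansions and unrefined minimal $K$-types}, Amer. J. Math. \textbf{125} (2003), 1199--1234.

\bibitem[KST16]{KST16} J.-L. Kim, S.\,W. Shin and N. Templier, \emph{Asymptotics and local constancy of characters of $p$-adic groups}, in: Families of automorphic forms and the trace formula, Simons Symposia, Springer, 2016.

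\bibitem[KST20]{KST20} J.-L. Kim, S.\,W. Shin and N. Templier, \emph{Asymptotic behavior of supercuspidal representations and Sato--Tate equidistribution for families}, Adv. Math. \textbf{362} (2020).

\bibitem[La19]{La19} E. Lapid, \emph{On the support of matrix coefficients of supercuspidal representations of the general linear group over a local non-archimedean field}, Math. Z. \textbf{293} (2019).

\bibitem[MS19]{MS19} S. Marshall and S.\,W. Shin, \emph{Endoscopy and cohomology in a tower of congruence manifolds for $U(n,1)$}, Forum Math. Sigma \textbf{7} (2019).

\bibitem[Me06]{Me06} R. Meyer, \emph{Homological algebra for Schwartz algebras of reductive $p$-adic groups}, in: Noncommutative geometry and number theory, Aspects Math. E37, Vieweg, 2006.

\bibitem[MeS10]{MeS10} R. Meyer and M. Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. \textbf{647} (2010), 115--150.

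\bibitem[MeS12]{MeS12} R. Meyer and M. Solleveld, \emph{Characters and growth of admissible representations of reductive $p$-adic groups}, J. Inst. Math. Jussieu \textbf{11} (2012), 289--331.

\bibitem[MP94]{MP94} A. Moy and G. Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994), 393--408.

\bibitem[Re10]{Re10} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es 17, Soc. Math. France, 2010.

\bibitem[SS97]{SS97} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{85} (1997), 97--191.

\bibitem[Vi90]{Vi90} M.-F. Vign\'eras, \emph{On formal dimensions for reductive $p$-adic groups}, in: Festschrift in honor of I.\,I. Piatetski-Shapiro, Part I, Israel Math. Conf. Proc. 2, Weizmann, 1990.

\end{thebibliography}
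\end{document}
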